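# Graph Searching, Multiple Robbers and the Cost of Monotonicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Puchala and Rabinovich proved that if $k$ cops catch one visible robber on a directed graph monotonously, then $rk$ cops catch $r$ robbers monotonously. We remove monotonicity from the hypothesis: if $k$ cops catch one robber in any way, then $O(rk^{3/2})$ cops catch $r$ robbers monotonously. The case $r=1$ shows that the monotonicity cost of DAG-width is bounded, which answers a long-standing question. Under the original hypothesis we lower the bound to $r(k-1)+1$, which is optimal for two robbers.

## 1 Introduction

Many complexity measures for graphs count the cops needed to catch a robber. A cops' strategy yields a useful decomposition of the graph if it is *monotone*, that is, if the robber never regains a vertex he has lost. For tree-width this requirement costs nothing [10]. For directed graphs one has to distinguish the DAG-width $\mathrm{dw}(G)$, which counts the cops of a monotone strategy [1], from the number $\mathrm{nm}(G)$ of cops needed by an arbitrary strategy.

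Motivated by parity games with bounded imperfect information, Puchala and Rabinovich [8,9] introduced the number $\mathrm{dw}_r(G)$ of cops needed to catch $r$ robbers monotonously. Their main technical result is $\mathrm{dw}_r(G)\le r\cdot\mathrm{dw}(G)$. They inferred that such games are in PTIME on graphs of bounded DAG-width. Recent preprints give polynomial algorithms for all parity games with perfect information (see [3] and its references), which supersede this application. We therefore concentrate on graph searching.

The theorem of [8] needs a monotone strategy to start from. Whether $\mathrm{dw}(G)$ is bounded by any function of $\mathrm{nm}(G)$ is left open in [1,6,7,8,9]. Kreutzer and Ordyniak [7] showed that the ratio of the two numbers can approach $4/3$. The closest positive result is due to Kaiser, Kreutzer, Rabinovich and Siebertz [6]. They turn a *weakly monotone* strategy for $k$ cops into a monotone one for $O(k^2)$ cops, and deduce that DAG-width is at most quadratic in Kelly-width.

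Our main result is that, for all $G$ and $r$,
$$\mathrm{dw}_r(G)\;\le\; r\,(\mathrm{dw}(G)-1)+1\;\le\;300\,r\cdot\mathrm{nm}(G)^{3/2}.$$
The first inequality sharpens the theorem of [8]. The second removes the hypothesis of [6] and also lowers its exponent.

The difficulty is that a monotone strategy must keep every cop that the robber can reach, so cops accumulate. We keep these cops sparse: a set with few out-neighbours contains few of them. To find room for new cops we use a theorem from social choice, due to Jiang, Munagala and Wang [5], with the old cops as voters.

The linear dependence on $r$ is necessary, see Section 6. We do not settle whether the exponent $3/2$ can be lowered to $1$.

## 2 Preliminaries

Throughout, $G=(V,E)$ is a finite non-empty directed graph. For $A\subseteq V$, let $\partial A$ be the set of vertices outside $A$ with a predecessor in $A$. Put $N[A]=A\cup\partial A$ and $b(A)=|\partial A|$. The set $\mathrm{Reach}_A(R)$ consists of the vertices reachable from $R\cap A$ by paths inside $A$.

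We call $A$ *closed in* $B$, written $A\sqsubseteq B$, if $A\subseteq B$ and $\partial A\cap B=\emptyset$. In that case $\partial A\subseteq\partial B$, and $A\cap B'\sqsubseteq B'$ for all $B'\subseteq B$. The relation is transitive, and unions of closed subsets are closed.

For a fixed set $B$, let
$$\beta_B(A)=|\partial A\setminus N[B]|=|N[A]\setminus N[B]|-|A\setminus N[B]|.$$
This is a coverage function minus a modular function, so it is submodular. Being non-negative, it is also subadditive. Both properties hold in particular for $b=\beta_\emptyset$.

### 2.1 Graph searching games

We use the game of [8]. In a position $(U,R)$ the cops occupy $U$ and the robbers occupy $R$, where $|R|\le r$. Initially $U=\emptyset$ and the robbers choose $R$. In each round the cops announce a set $U'$. The robbers then choose a set $R'$ of at most $r$ vertices outside $U'$, each reachable from $R$ in $G-(U\cap U')$, and play continues from $(U',R')$. The cops' move is *monotone* if no vertex of $U\setminus U'$ is reachable in this way.

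The number $\mathrm{dw}_r(G)$ is the least number of cops that can force $R=\emptyset$ by monotone moves, and $\mathrm{dw}=\mathrm{dw}_1$. Allowing all moves against one robber defines $\mathrm{nm}(G)$.

The *territory* of $(U,R)$ is $T=\mathrm{Reach}_{V\setminus U}(R)$. Note that $\partial T\subseteq U$. The cops *block* a set $Z$ by announcing $\partial T\cup(Z\cap T)$. This move is monotone, and the next territory is closed in $T\setminus Z$. Our cops' strategies consist of blocking moves, so we only have to count cops and prove termination.

### 2.2 Stable committees

We need the following special case of [5, Theorem 1]. A maximum over the empty set is $0$.

**Theorem 1.** [5] *Suppose that each of finitely many candidates $S$ has a weight $\sigma(S)>0$ and receives a score $\ell_x(S)\ge0$ from each of $n\ge 1$ voters $x$. For every $K>0$ there is a set $\mathcal C$ of candidates of total weight at most $K$ such that, for every candidate $S$, fewer than $32\,\sigma(S)\,n/K$ voters satisfy $\ell_x(S)>\max_{M\in\mathcal C}\ell_x(M)$.*

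## 3 Non-monotone strategies and imperfect information

We first state the main result and its consequences. It follows directly from Theorems 4 and 8 below.

**Theorem 2.** *For all $G$ and $r\ge1$,*
$$\mathrm{dw}_r(G)\le r(\mathrm{dw}(G)-1)+1\le300\,r\cdot\mathrm{nm}(G)^{3/2}.$$

**Corollary 3.**

1. *If a parity game on $G$ has imperfect information of size at most $r$, then its powerset graph $\overline G$, as defined in [8], has DAG-width at most $300\,r\,2^{r-1}\,\mathrm{nm}(G)^{3/2}$.*
2. *Graphs of Kelly-width $k$ have DAG-width $O(k^{3/2})$.*

*Proof.* By [8, Lemma 2], $\mathrm{dw}(\overline G)\le2^{r-1}\mathrm{dw}_r(G)$. By [4], Kelly-width $k$ implies $\mathrm{nm}(G)\le2k$. Apply Theorem 2 in both cases. □

## 4 From one robber to $r$ robbers

**Theorem 4.** *For all $G$ and $r\ge 1$, $\mathrm{dw}_r(G)\le r(\mathrm{dw}(G)-1)+1$.*

As in [8], we describe the territory by at most $r$ stages of a single play against one robber. The saving comes from counting the cops that this play prescribes but that are never placed. Let $w=\mathrm{dw}(G)-1$.

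**Lemma 5.** *There is a family $\mathcal F$ of sets $F$ with $b(F)\le w$, each with a distinguished vertex $\varphi(F)\in F$, such that $\mathrm{Reach}_D(u)\in\mathcal F$ whenever $u\in D$ and either $D=V$ or $D=F\setminus\{\varphi(F)\}$ with $F\in\mathcal F$.*

*Proof.* Fix a monotone winning strategy for $w+1$ cops. Put $F$ into $\mathcal F$ if, at some point of a consistent play, $F$ is contained in the territory and the cops announce a set $U'$ with $\partial F\subseteq U'$ and $F\cap U'\ne\emptyset$. Then $b(F)\le w$. Choose $\varphi(F)\in F\cap U'$.

Every non-empty territory $T$ of a consistent play is in $\mathcal F$. Indeed, if the robber waits, monotonicity keeps $\partial T$ occupied, and eventually a cop is announced in $T$. This covers the case $D=V$.

Now let $F'=\mathrm{Reach}_{F\setminus\{\varphi(F)\}}(u)$, so that $\partial F'\subseteq U'$. If $F'$ meets $U'$, it is in $\mathcal F$ by definition. Otherwise it is the territory after the robber's move to $u$. □

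A *trail* is a sequence $V=D_0\supseteq F_1\supset D_1\supseteq\dots\supset D_n$ in which $F_{i+1}=\mathrm{Reach}_{D_i}(u_i)$ for some $u_i\in D_i$, and $D_{i+1}=F_{i+1}\setminus\{\varphi(F_{i+1})\}$. Thus $b(D_i)\le w+1$. A *layering* of $T$ consists of a trail and sets $O_i\sqsubseteq D_i$ with union $T$, at most $r$ of which are non-empty.

In the next two lemmata, $T$ has a layering and $T=\mathrm{Reach}_T(R)$ for some $R\subseteq T$ with $|R|\le r$.

**Lemma 6.** *$b(T)\le rw$.*

*Proof.* Assign to each $u\in T$ an index $i$ with $u\in O_i$, and let $A_u=\mathrm{Reach}_{D_i}(u)\subseteq O_i$. Let $\Gamma$ be the least superset of $R$ that contains $\partial A_u\cap T$ for all $u\in\Gamma$. The union of the $A_u$ with $u\in\Gamma$ contains $R$ and is closed in $T$, so it equals $T$. Hence $\Delta=\bigcup_{u\in\Gamma}\partial A_u$ contains the disjoint sets $\partial T$ and $\Gamma\setminus R$.

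If $w=0$ then $\Delta=\emptyset$, so let $w\ge1$. Suppose that $n_i\ge1$ vertices of $\Gamma$ have index $i$. They contribute at most $w$ vertices to $\Delta$ if $n_i=1$, and at most $b(D_i)\le w+1$ otherwise. In both cases this is at most $w-1+n_i$. Therefore $b(T)\le r(w-1)+|\Gamma|-|\Gamma\setminus R|\le rw$. □

**Lemma 7.** *If $T\neq\emptyset$, then $T\setminus\{v\}$ has a layering for some $v\in T$.*

*Proof.* Take $R$ inclusion-minimal. For a layering write $P_i=\bigcup_{j<i}O_j$. Then $T\setminus P_i\subseteq D_i$. Also $P_i\sqsubseteq T$, because $\partial O_j$ misses $D_j$ and hence all later layers.

Cut the trail at the last index $m$ with $O_m\not\subseteq P_m$. As $P_m$ is a proper closed subset of $T$, there is some $u\in R\setminus P_m\subseteq D_m$. Prolong the trail with $u_i=u$ and empty layers until $u\notin D_n$. For this trail, choose a layering of $T$ with $(|O_0|,\dots,|O_n|)$ lexicographically least.

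Set $F_{n+1}=\emptyset$, $R_i=R\cap(D_i\setminus F_{i+1})$ and $K_i=\mathrm{Reach}_{O_i}(R_i)$. The sets $R_i$ are disjoint and miss $u$, so at most $r-1$ of the $K_i$ are non-empty. Moreover,
$$O_i\subseteq P_i\cup K_i\cup F_{i+1}.$$
To see this, take a path in $T$ from $R$ to a vertex outside $P_i\cup F_{i+1}$. By closedness it avoids $P_i$, so it lies in $D_i$ and avoids $F_{i+1}$. Thus it lies in $O_i$ and starts in $R_i$.

In particular $O_n=K_n$, by the choice of the layering. By minimality of $R$, the vertex $u$ is in no $K_i$. Hence $O_i\ne K_i$ for some $i<n$. Choose such an $i$, with $K_i=\emptyset$ if possible. Replace $O_i$ by $K_i$, and $O_{i+1}$ by $O_{i+1}\cup(O_i\cap D_{i+1})$.

If $K_i=\emptyset$, the number of non-empty layers does not grow. Otherwise it was at most $r-1$ and grows by at most one. We obtain a layering of $T$ or of $T\setminus\{\varphi(F_{i+1})\}$. It is lexicographically smaller, so it is not a layering of $T$. □

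*Proof of Theorem 4.* The first territory has a layering with the single layer $O_0$. Given a territory with a layering, the cops block the vertex $v$ from Lemma 7. By Lemma 6 this takes at most $rw+1$ cops. The next territory is closed in $T\setminus\{v\}$, so it inherits a layering by intersection. The territory shrinks in each move, and the cops win. □

## 5 From arbitrary strategies to monotone strategies

**Theorem 8.** *For all $G$, $\mathrm{dw}(G)\le300\cdot\mathrm{nm}(G)^{3/2}$.*

Throughout this section, let
$$k=\mathrm{nm}(G),\qquad q=\lceil12\sqrt k\rceil,\qquad C=6(q+1).$$

### 5.1 Pieces and sparse sets

The family of *pieces* is the least family that contains $\emptyset$ and is closed under the following rule: if $P$ is a piece, $Q$ is a piece or a singleton, and $b(P\cup Q)\le k$, then $P\cup Q$ is a piece. A *subpiece* of a set is a piece contained in it. We write ${\downarrow}\mathcal M$ for the family of subpieces of members of $\mathcal M$.

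By taking a shortest derivation, every non-empty piece can be *split* as $P_1\cup Q$, where $P_1$ is a proper subpiece and $Q$ is a proper subpiece or a singleton. The next lemma uses the uncrossing argument familiar from monotonicity proofs such as [2].

**Lemma 9.** *Let $P$ be a piece and let $Q$ be a piece or a singleton.*

1. *If $b(B\cup S)\ge b(B)$ for all subpieces $S$ of $P$, then $B\cap P$ is a piece.*
2. *If $S\subseteq P\cup Q$ and $b(S)\le k$, then there is a piece $S^*$ with $S\subseteq S^*\subseteq P\cup Q$ and $b(S^*)\le b(S)$.*
3. *$V$ is a piece.*

*Proof.* (1) Submodularity gives $b(B\cap S)\le b(S)\le k$ for all subpieces $S$ of $P$. By splitting $S$ and induction on $|S|$, each $B\cap S$ is a piece.

(2) Let $S^*$ minimize $b$ among the sets between $S$ and $P\cup Q$. By (1), $S^*\cap P$ is a piece, and $S^*\cap Q$ is a piece or a singleton. Since $b(S^*)\le k$, their union is a piece.

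(3) Call a set *small* if it is contained in a piece. By (2), a set $S$ with $b(S)\le k$ is small if it is covered by two small sets, or by a small set and a vertex.

Consider a position $(U,\{v\})$ from which $k$ cops win, not necessarily monotonously. We show that its territory is small, by induction on the number of rounds they need. Let $U'$ be an optimal move and let $T'=\mathrm{Reach}_{V\setminus(U\cap U')}(v)$. By induction, the sets $\mathrm{Reach}_{V\setminus U'}(u)$ with $u\in T'\setminus U'$ are small. Their union is $T'\setminus U'$.

Starting from $\emptyset$, add these sets one at a time, and then add the vertices of $T'\cap U'$ one at a time. Every intermediate set $S$ has $\partial S\subseteq U'$ and is therefore small. So $T'$, which contains the territory, is small.

Finally, $V$ is the union of the small sets $\mathrm{Reach}_V(v)$, and all partial unions have $b=0$. Hence $V$ is small, and so it is a piece. □

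A subset $X$ of a piece $L$ is *sparse in $L$* if $|X\cap S|\le C\,b(S)$ for all $S\subseteq L$. Then $|X|\le Ck$. It suffices to check this condition for subpieces: use Lemma 9(2) if $b(S)\le k$, and use $L$ itself otherwise.

**Lemma 10.** *Let $X$ be sparse in a non-empty piece $L$, and let the territory be closed in $L\setminus X$. Then $300k^{3/2}$ cops can force, by blocking moves, a territory that is closed in $F\setminus X'$, where $F$ is a proper subpiece of $L$ and $X'$ is sparse in $F$.*

Theorem 8 follows by iterating this lemma from $L=V$ and $X=\emptyset$. It remains to prove the lemma.

Fix $L$ and $X$, and define the *slack* of $S\subseteq L$ as
$$\sigma(S)=C\,b(S)-|X\cap S|.$$
It is the number of further cops that we may leave in $S$. The function $\sigma$ is submodular and non-negative, hence subadditive.

### 5.2 Protecting sets of small slack

**Lemma 11.** *Every family $\mathcal P$ of subpieces of $L$ has a subfamily $\mathcal C$ with $\sum_{M\in\mathcal C}\sigma(M)\le32Ck$ such that*
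$$C\,\beta_B(S)\le2\sigma(S)\qquad\text{for all }S\in\mathcal P\text{ and all }B\supseteq\textstyle\bigcup\mathcal C.$$

*Proof.* If $X=\emptyset$, take $\mathcal C=\emptyset$. Otherwise we first find walks $\pi_x$ from each $x\in X$ to $\partial L$ such that every vertex is entered by at most $C$ of them.

Replace each $v\in N[L]$ by an arc $v^-\to v^+$ of capacity $C$, and each edge $(u,v)$ with $u\in L$ by an unbounded arc $u^+\to v^-$. Supply one unit at $x^+$ for each $x\in X$, and let the vertices $v^+$ with $v\in\partial L$ be sinks. For a finite cut, let $S\subseteq L$ consist of those $v$ for which $v^+$ is on the source side. The cut has capacity at least $|X\setminus S|+C\,b(S)\ge|X|$. So an integral maximum flow gives the walks.

Let $\ell_x(S)$ be the number of vertices in the longest initial segment of $\pi_x$ that lies in $S$. Apply Theorem 1 with voters $X$, the members of $\mathcal P$ of positive slack as candidates, and $K=32Ck$. Add all members of slack zero to the resulting set $\mathcal C$. For every $S\in\mathcal P$, at most $\sigma(S)$ voters then satisfy $\ell_x(S)>\max_{M\in\mathcal C}\ell_x(M)$.

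For every other $x\in X\cap S$, the first vertex of $\pi_x$ outside $S$ is entered from a member of $\mathcal C$, so it lies in $\partial S\cap N[B]$. Hence
$$|X\cap S|\le\sigma(S)+C\,(b(S)-\beta_B(S)),$$
which is the claim. □

### 5.3 Invariants and moves

We describe the territory $T$ by a *configuration* $(H,F,Y)$. Here $F$ is a proper subpiece of $L$ to which the cops are trying to confine the robber, $H\subseteq L$ covers the rest of the territory, and $Y$ holds the new cops in $F$. We require three invariants.

**(Terr)** $T\sqsubseteq(H\cup F)\setminus(X\cup Y)$.

**(Guard)** $\partial H\cap F\subseteq Y\subseteq F\setminus H$.

**(Slack)** $|Y\cap S|\le\sigma(S)$ for all subpieces $S$ of $F$.

The initial configuration is $(L,\emptyset,\emptyset)$. If we reach one with $H\subseteq F$, then Lemma 10 holds with $X'=(X\cap F)\cup Y$. We ignore the possibility that the robber is caught earlier.

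The cops shrink $H$ as follows. They place nothing in $F$ while the robber stays, and they are rid of $Y$ when he leaves.

**Lemma 12.** *Let $(H,F,Y)$ be a configuration. Let $H'\subseteq H$ and $Z\subseteq H\setminus H'$, and let $\mathcal M$ be a non-empty family of pieces with $H\subseteq H'\cup Z\cup\bigcup\mathcal M$. Suppose that $Z$ contains every vertex of $H\setminus H'$ that lies in $\partial H'$, in $\partial F$, or in $\partial M$ for some $M\in\mathcal M$. Then the cops can establish (Terr) and (Guard) for one of the triples*

- (Stay) $\;(H'\cup(F\cap H),\,F,\,Y)$,
- (Leave) $\;(H',\,M,\,M\cap(Z\cup\partial H))$ *with* $M\in\mathcal M$.

*They announce only vertices of $X\cup Y\cup\partial F\cup\partial H\cup Z$.*

*Proof.* The cops block $Z\setminus F$. Suppose that the robber is now in $H'\cup F$. Every edge from $H'\cup F$ to the rest of $H\cup F$ ends in $Z\setminus F$, so (Terr) holds for (Stay). The set $H'\cup(F\cap H)$ is contained in $H$ and has the same intersection with $F$. So (Guard) is inherited.

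Otherwise the robber is in $H$. By (Guard), his territory is closed in $H\setminus(X\cup(Z\setminus F))$. The cops block $Z$ and obtain a territory $T'\sqsubseteq H\setminus(X\cup Z)$. The robber is in $H'\cup M$ for some $M\in\mathcal M$, and the hypothesis on $Z$ gives $T'\subseteq H'\cup M$.

Let $Y'=M\cap(Z\cup\partial H)$. We have $\partial T'\subseteq X\cup Z\cup\partial H$, and $Z\cup\partial H$ misses both $T'$ and $H'$. Hence $T'\sqsubseteq(H'\cup M)\setminus(X\cup Y')$ and $Y'\subseteq M\setminus H'$. Finally, $\partial H'\subseteq Z\cup\partial H$ gives $\partial H'\cap M\subseteq Y'$. □

### 5.4 Sweeping towards a base

We now fix a set $B$, the *base*, and shrink $H$ towards it. Write $\beta=\beta_B$, so that $\beta(B)=0$, and let
$$\gamma_H(S)=\beta(H)-\beta(H\cup S).$$
We use three inequalities:
$$\gamma_{H'}(S)\le\gamma_H(S)\quad\text{if }S\cap H\subseteq H'\subseteq H,\tag{1}$$
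$$\beta(S\cap H)\le\beta(S)+\gamma_H(S),\tag{2}$$
$$|(S\cap\partial H)\setminus N[B]|\le\beta(S)+\gamma_H(S).\tag{3}$$
The first is submodularity for $H'\cup S$ and $H$. The second is submodularity for $S$ and $H$. The third follows from $\partial(H\cup S)\subseteq(\partial H\setminus S)\cup\partial S$.

Call $H$ *tame* for a family $\mathcal M$ of pieces if $\gamma_H(S)\le q\,\beta(S)$ for all $S\in{\downarrow}\mathcal M$. By (3), guarding a tame set puts few cops into any such $S$. The next lemma preserves tameness with the same $q$, so that errors do not add up over the rounds. It is the source of the exponent $3/2$.

**Lemma 13.** *Let $H\supseteq B$ be tame for $\mathcal M$, and let $Z_0\subseteq H$ with $|Z_0|\le6k$. There is $\mathcal L'\subseteq{\downarrow}\mathcal M$ with $\sum_{S\in\mathcal L'}\beta(S)\le k$ such that $H'=B\cup(H\cap\bigcup\mathcal L')$ is tame for $\mathcal M$ and*
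$$|(S\cap Z_0)\setminus H'|\le q\,\beta(S)\qquad\text{for all }S\in{\downarrow}\mathcal M.\tag{4}$$

*Proof.* Start with $\mathcal L'=\emptyset$, and update $H'$ whenever $\mathcal L'$ grows. First add pieces violating (4) as long as there are any. Each added $S$ covers more than $q\beta(S)$ new vertices of $Z_0$. So their values of $\beta$ sum to at most
$$g:=6k/q\le\sqrt k/2.$$
Let $O$ be the union of $B$ and these pieces, and let $H_1=O\cap H$ be the current $H'$. Then $\beta(O)\le g$. By (2) and tameness, $\beta(H_1)\le(q+1)g$.

Next add pieces $S\in{\downarrow}\mathcal M$ with $\gamma_{H'}(S)>q\beta(S)$ as long as there are any. This preserves (4). Such a step turns $H'$ into $H''=H'\cup(S\cap H)$. Since $H''\cup S=H'\cup S$, inequality (1) gives
$$\beta(H')-\beta(H'')=\gamma_{H'}(S)-\gamma_{H''}(S)>q\beta(S)-\gamma_H(S)\ge0.$$
Thus $\beta(H')$ drops in each step. In particular $q\beta(S)<\beta(H')\le(q+1)g$, so $\beta(S)\le2g$.

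The final $H'$ satisfies $O\cap H'=H_1$. By submodularity, the number of steps is at most
$$\beta(H_1)-\beta(H')\le\beta(O)-\beta(O\cup H')\le g.$$
Altogether $\sum_{S\in\mathcal L'}\beta(S)\le g+2g^2\le k$. □

**Lemma 14.** *Let $(H,F,Y)$ be a configuration in which $A=F\cap H$ is a piece. Let $H=B\cup A\cup M_0$ for a piece $M_0\not\subseteq A$. Let $\mathcal Q$ consist of the subpieces of $A$ and the proper subpieces of $M_0$. Suppose that $b(B)\le65k$ and that all $S\in\mathcal Q$ satisfy*
$$b(B\cup S)\ge b(B)\qquad\text{and}\qquad C\beta(S)\le2\sigma(S).\tag{5}$$
*Then $300k^{3/2}$ cops can reach either the configuration $(B\cup A,F,Y)$ or a configuration $(B,F',Y')$ with $F'\in\mathcal Q$.*

*Proof.* The cops play in rounds. They update the configuration, the piece $A$ and a family $\mathcal L$ of pieces, subject to the following invariants.

**(Cover)** $B\subseteq H\subseteq B\cup A\cup\bigcup\mathcal L$ and $F\cap H\subseteq A\subseteq F$.

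**(Tame)** $H$ is tame for $\mathcal L\cup\{A\}$.

**(Light)** $\sum_{M\in\mathcal L}\beta(M)\le k$.

These hold initially with $\mathcal L=\{M_0\}$, because $\gamma_H(S)=0$ for $S\subseteq H$.

*A round.* Delete from $\mathcal L$ all subsets of $A$, and stop if nothing remains. Otherwise split an inclusion-maximal $P\in\mathcal L$ as $P_1\cup Q$. Let $\mathcal M$ consist of $A$, $P_1$ and the members of $\mathcal L\setminus\{P\}$. If $Q$ is a proper subpiece of $P$, add it to $\mathcal M$ and put $W=\emptyset$. Otherwise let $W$ be the singleton $Q$. Define
$$Z_0=H\cap\Bigl(W\cup\bigcup_{M\in\mathcal M\cup\{F\}}(\partial M\setminus N[B])\Bigr).$$
By (Light), $|Z_0|\le1+k+4k\le6k$. Take $\mathcal L'$ and $H'$ from Lemma 13, and let
$$Z=(Z_0\cup\partial H')\cap(H\setminus H').$$
Since $N[B]\setminus H'\subseteq\partial H'$, Lemma 12 applies. The cops play accordingly and replace $\mathcal L$ by $\mathcal L'$. In case (Stay) they keep $A$. In case (Leave), with new piece $M$, they set $A=M$.

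*Termination.* After the round, the family ${\downarrow}(\mathcal L\cup\{A\})$ is contained in ${\downarrow}\mathcal M$. It has thus gained no member and lost $P$, so there are finitely many rounds. As $P=M_0$ in the first round, we always have ${\downarrow}\mathcal M\subseteq\mathcal Q$. In particular, all members of $\mathcal M$ are proper subpieces of $L$.

*The invariants.* (Cover) and (Light) are immediate. (Tame) follows from (1) in case (Stay), and from Lemma 13 in case (Leave). It remains to check (Slack) in case (Leave). We check it for the larger set
$$Y^+=M\cap(Z\cup\partial H\cup\partial B).$$
As $B\subseteq H'\subseteq H$,
$$Y^+\subseteq\partial B\;\cup\;(\partial H\setminus N[B])\;\cup\;(\partial H'\setminus N[B])\;\cup\;(Z_0\setminus H').$$
Let $S$ be a subpiece of $M$. Since $b(B\cup S)=b(B)-|S\cap\partial B|+\beta(S)$, condition (5) gives $|S\cap\partial B|\le\beta(S)$. By (3) and tameness, each of the next two sets meets $S$ in at most $(q+1)\beta(S)$ vertices. The last set is bounded by (4). Hence
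$$|Y^+\cap S|\le(3q+3)\beta(S)=\tfrac12C\beta(S)\le\sigma(S).$$

*The final configuration.* When the rounds stop, $B\subseteq H\subseteq B\cup A$. If (Leave) never occurred, then $F$, $Y$ and $A=F\cap H$ are unchanged, and $H=B\cup A$. Otherwise $F\in\mathcal Q$ and $H\cup F=B\cup F$. The cops then block $\partial B\cap F$ and reach $(B,F,Y\cup(\partial B\cap F))$. The last component is the set $Y^+$ of the last (Leave), so (Slack) holds.

*The number of cops.* In each round, and in the final move, all announced vertices lie in
$$X\cup Y\cup\partial F\cup\partial B\cup(\partial H\setminus N[B])\cup(\partial H'\setminus N[B])\cup Z_0.$$
We have $|X|\le Ck$ and $|Y|\le\sigma(F)\le Ck$. Subadditivity, (2) and the invariants give $\beta(H)\le2(q+1)k$ and $\beta(H')\le(q+1)k$. The total is at most
$$2Ck+k+65k+3(q+1)k+6k=(15q+87)k\le300k^{3/2}.\qquad\square$$

### 5.5 Choosing the bases

We now supply the bases for Lemma 14. This concludes the proof of Theorem 8.

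*Proof of Lemma 10.* The cops play in phases. Each phase starts with a configuration $(H,F,Y)$ and a family $\mathcal C$ of pieces satisfying

**(Phase)** $A=F\cap H$ is a piece, $H=A\cup\bigcup\mathcal C$, and $\sum_{M\in\mathcal C}\sigma(M)\le32Ck$.

The first phase starts with $(L,\emptyset,\emptyset)$ and $\mathcal C=\{L\}$. If $\bigcup\mathcal C\subseteq A$, then $H\subseteq F$ and we are done. Otherwise choose an inclusion-maximal $P\in\mathcal C$ with $P\not\subseteq A$, and let
$$\mathcal P={\downarrow}(\mathcal C\cup\{A\})\setminus\{P\}.$$
This family is closed under taking subpieces. It contains $A$ and all proper subpieces of $P$. Let $\mathcal C'\subseteq\mathcal P$ be given by Lemma 11, and put $B_0=\bigcup\mathcal C'$.

Call a set *built* if it is obtained from $B_0$ by adding members of $\mathcal P\cup\{P\}$ one at a time, with $b\le65k$ throughout. Any union $U$ of members of $\mathcal C\cup\mathcal C'$ satisfies
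$$C\,b(U)=\sigma(U)+|X\cap U|\le64Ck+Ck.$$
So $B_0\cup\bigcup\mathcal C$ is built, and the following invariant holds at the start of the phase.

**(Built)** $A=F\cap H$ belongs to $\mathcal P$, and $H=U\cup A$ for a built set $U$.

Suppose that $H\ne B_0\cup A$. Following the construction of $U$, we find a built set $B$ and some $M_0\in\mathcal P\cup\{P\}$ with
$$B\cup A\ne H=B\cup A\cup M_0.$$
Among all such pairs, minimize first $|M_0|$ and then $b(B)$.

We verify (5). Let $S$ be a subpiece of $A$ or a proper subpiece of $M_0$. Then $S\in\mathcal P$, so Lemma 11 gives the second inequality. Moreover, $B\cup S\cup A\ne H$: this is clear if $S\subseteq A$, and follows from the minimality of $|M_0|$ otherwise. If $b(B\cup S)<b(B)$, then $B\cup S$ would be built and $(B\cup S,M_0)$ would be a better pair. So the first inequality holds as well.

Apply Lemma 14. In its first outcome, $H$ becomes $B\cup A$ and $A$ is unchanged. In its second outcome, $H$ becomes $B$ and $A$ becomes $F'\cap B$. This set is a piece by (5) and Lemma 9(1), and it belongs to $\mathcal P$ because $F'$ does. In both cases (Built) is preserved and $H$ shrinks.

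After finitely many repetitions $H=B_0\cup A$, so (Phase) holds with $\mathcal C'$ in place of $\mathcal C$. The new family ${\downarrow}(\mathcal C'\cup\{A\})$ is contained in $\mathcal P$, and is therefore strictly smaller than the old one. Hence there are only finitely many phases. □

## 6 The robbers hierarchy

Theorem 25 of [8] gives graphs of DAG-width $k$ on which about $rk/4$ cops are needed against $r$ robbers. We keep its idea of using robbers in pairs and obtain about twice this bound.

**Theorem 15.** *For all $k\ge2$ and $r\ge1$ there is an undirected graph $G$ with $\mathrm{nm}(G)\le\mathrm{dw}(G)\le k$ and*
$$\mathrm{dw}_r(G)\ge(\lfloor r/2\rfloor+1)(k-1)+1.$$

*Proof.* Let $w=k-1$ and $s=\lfloor r/2\rfloor+1$. Take a full rooted tree of branching degree $sw+2$ and depth $(s+1)(w+1)$. Join each vertex $v$ to the set $A(v)$ of its $w$ nearest proper ancestors, or to all of them if there are fewer. Then $k$ cops win monotonously by descending through the sets $A(v)\cup\{v\}$.

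Against $sw$ cops, one robber starts at the root. A robber moves only when he is attacked, that is, when a cop is announced on his vertex, and he then goes to a free child. All proper ancestors of a robber's vertex $v$ have thus been occupied. In a monotone play they stay outside the territory, so the cops cannot leave $A(v)$.

Once the first robber has depth $w$, we keep the robbers on pairwise incomparable vertices, in groups of one or two. Robbers in different groups have disjoint sets $A(v)$, and moving down preserves this. While there are fewer than $s$ groups, an attacked single robber is replaced by a pair on two free children. This needs at most $2(s-1)\le r$ robbers. When one member of a pair has moved $w$ more times, the two sets $A(v)$ are disjoint, and the pair is dissolved into two groups.

If the cops stop attacking, the play is infinite. Otherwise there are at least $s$ groups before any robber reaches a leaf. All $sw$ cops are then tied to the sets $A(v)$, and no further attack is monotone. □

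Thus the bound of Theorem 4 is attained for $r=2$, and it is optimal within a factor of two for every $r$. Its exact form for $r\ge3$ remains open, as does the question whether $\mathrm{dw}(G)=O(\mathrm{nm}(G))$.

## References

1. D. Berwanger, A. Dawar, P. Hunter, S. Kreutzer, J. Obdržálek. The DAG-width of directed graphs. *J. Combin. Theory Ser. B* 102 (2012), 900–923.
2. D. Bienstock, P. Seymour. Monotonicity in graph searching. *J. Algorithms* 12 (1991), 239–245.
3. C. Comin. Explicit strongly polynomial bounds for mean-payoff and parity games. arXiv:2612.09645.
4. P. Hunter, S. Kreutzer. Digraph measures: Kelly decompositions, games, and orderings. *Theoret. Comput. Sci.* 399 (2008), 206–219.
5. Z. Jiang, K. Munagala, K. Wang. Approximately stable committee selection. STOC 2020. arXiv:1910.14008.
6. Ł. Kaiser, S. Kreutzer, R. Rabinovich, S. Siebertz. Directed width measures and monotonicity of directed graph searching. arXiv:1408.4745.
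7. S. Kreutzer, S. Ordyniak. Digraph decompositions and monotonicity in digraph searching. WG 2008. arXiv:0802.2228.
8. B. Puchala, R. Rabinovich. Graph searching, parity games and imperfect information. arXiv:1110.5575.
9. B. Puchala, R. Rabinovich. Parity games, imperfect information and structural complexity. arXiv:1703.00683.
10. P. Seymour, R. Thomas. Graph searching and a min-max theorem for tree-width. *J. Combin. Theory Ser. B* 58 (1993), 22–33.
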